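\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{fullpage}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{thm}
\declaretheorem[name=Corollary,sibling=thm]{cor}
\declaretheorem[name=Proposition,sibling=thm]{prop}
\declaretheorem[name=Definition,sibling=thm,style=definition]{defn}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Mgn}{\mathcal{M}_{g,n}}
\newcommand{\Mgnb}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Mrt}{\mathcal{M}^{\mathrm{rt}}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\Effb}{\overline{\operatorname{Eff}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Res}{\operatorname*{Res}}

\title{On the effective cone of divisors of $\mathcal{M}_{g,n}$ in large genus}
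\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For non-negative $a_1,\dots,a_n$ with sum $2g-2$, we show that the largest $t$ for which
$\sum a_i(a_i+2)\psi_i-12t\lambda$
is pseudo-effective, on $\Mgn$ or on $\Mgnb$, is $1+O(1/\log g)$, uniformly in $n$ and the $a_i$. It follows that as $g\to\infty$
\begin{itemize}
\item the slope of the universal curve is asymptotic to $g^2/3$, two thirds of the slope of the Weierstrass divisor, and
\item for fixed $n$ the rescaled pseudo-effective cone of $\Mgn$ converges to an explicit cone, which is not polyhedral for $n\geq 2$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about effective divisors on $\Mb_g$ is expressed through the slope
\begin{equation*}
s_g:=\inf\left\{s \;\big|\; s\lambda-\delta \text{ is effective on } \Mb_g\right\},
\end{equation*}
which has been studied since the first results on the Kodaira dimension~\cite{HarrisMumford}\cite{HarrisMorrison}\cite{FarkasPopa}\cite{CFM}. Bakker and Grushevsky~\cite{BG} recently proved that $s_g$ has order $(\log g)^{-2}$. With marked points a new question appears, since the coefficient of $\lambda$ in an effective divisor can be negative. Farkas and Tarasca~\cite[\S1.1]{FarkasTarasca} asked for a notion of slope on the universal curve and for an analogue of the Slope Conjecture. In this paper we determine, asymptotically in $g$ and for every number of marked points, how negative the coefficient of $\lambda$ can be relative to those of the $\psi$ classes.

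We define the slope of $\Mgnb$ for $n\geq1$ to be
\begin{equation*}
s_{g,n}:=\inf\left\{s \;\big|\; s(\psi_1+\dots+\psi_n)-\lambda\in\Effb(\Mgnb)\right\}.
\end{equation*}
An effective divisor of class $c\sum\psi_i-\ell\lambda$ minus a non-negative combination of boundary classes, with $\ell>0$, has slope $c/\ell$, and this bounds $s_{g,n}$ from above. Cukierman~\cite{Cukierman} computed the class of the Weierstrass divisor in $\Mb_{g,1}$, which has slope $g(g+1)/2$. Eisenbud and Harris~\cite{EisenbudHarris} showed that every pointed Brill--Noether divisor is a non-negative combination of this class and the pullback of the Brill--Noether class, so none has smaller slope. The direct analogue of the Slope Conjecture would thus be $s_{g,1}=g(g+1)/2$. For $n$ dividing $g$, the divisors of Logan~\cite{Logan} give $s_{g,n}\leq g(g+n)/(2n^2)$.

In the other direction, Pandharipande~\cite{Pandharipande} used powers of $\psi$ as moving curves to bound $s_g$, and his integrals also give $s_{g,1}\geq g(g+4)/5$. Chen and Coskun~\cite{ChenCoskun} and Mullane~\cite{Mullane1}\cite{Mullane2} showed that $\Effb(\Mgnb)$ is not rational polyhedral for $g=1$, $n\geq3$ and for $g\geq2$, $n\geq2$. These results describe particular rays and faces of the cone and leave its size open.

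Our bounds come from the classes $\Theta_a$ that measure the N\'eron--Tate height of $\sum a_ip_i-K_C$, whose formula and semipositivity are found in the work of Hain~\cite{Hain}. They are pseudo-effective by the Hodge index theorem, and together with~\cite{BG} this bounds the cone from the inside. The new point is that no effective divisor does asymptotically better. In \S\ref{universal} we prove this for one marked point, in \S\ref{several} we pass to any number of points by induction, and in \S\ref{limit} we deduce the limit of the cone. Throughout we write
\begin{equation*}
H:=1+\frac12+\dots+\frac1{2g-2},
\end{equation*}
so that $H>2$ for $g\geq 3$ and $H\sim\log g$.

In \S\ref{universal} we obtain the slope of the universal curve.

\begin{restatable}{thm}{Universal}\label{thm:universal}
For $g\geq3$,
\begin{equation*}
\frac{g-1}{3}\left(g-\frac{2g-1}{H}\right)\;\leq\; s_{g,1}\;\leq\;\frac{4g(g-1)}{12-s_g}.
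\end{equation*}
In particular $s_{g,1}/g^2\to 1/3$ as $g\to\infty$.
\end{restatable}

The lower bound comes from the curve class $\lambda_g\lambda_{g-1}\Theta_{(2g-2)}^{g-2}$. The class $\lambda_g\lambda_{g-1}$, used by Faber~\cite{Faber} to evaluate tautological classes, is non-negative on effective cycles and vanishes over the boundary of $\Mb_g$. Away from this boundary $\Theta_a$ is a limit of semiample classes. The product therefore meets every effective divisor non-negatively, and the resulting bound needs no hypothesis on the boundary coefficients. The intersection numbers are read off from a product formula, Proposition~\ref{product}.

In \S\ref{several} we allow several marked points with unequal coefficients. A \emph{weight vector} is a tuple $a=(a_1,\dots,a_n)$ of non-negative real numbers with sum $2g-2$. Set
\begin{equation*}
\Psi_a:=\sum_{i=1}^n a_i(a_i+2)\psi_i .
\end{equation*}
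Every non-zero non-negative combination of the $\psi_i$ is a positive multiple of exactly one $\Psi_a$. Let $t(a)$ and $\overline t(a)$ be the suprema of the $t$ for which $\Psi_a-12t\lambda$ is pseudo-effective on $\Mgn$ and on $\Mgnb$ respectively.

\begin{restatable}{thm}{Main}\label{thm:main}
For $g\geq3$, $n\geq1$ and every weight vector $a$,
\begin{equation*}
1\leq t(a)\leq \frac{H}{H-2}\qquad\text{and}\qquad 1-\frac{s_g}{12}\leq\overline t(a)\leq t(a).
\end{equation*}
Hence $t(a)$ and $\overline t(a)$ are both $1+O(1/\log g)$, uniformly in $n$ and $a$.
\end{restatable}

Equal weights give the slope for every $n$, which may grow with $g$ at any rate.

\begin{restatable}{cor}{Slope}\label{cor:slope}
Uniformly in $n\geq1$,
\begin{equation*}
s_{g,n}=\frac{(g-1)(g-1+n)}{3n^2}\left(1+O\left(\frac1{\log g}\right)\right).
\end{equation*}
\end{restatable}

The proof of Theorem~\ref{thm:main} is by induction on $n$. Suppose an effective divisor violates the upper bound. Restricting its closure to a divisor of rational tails gives an effective class with fewer marked points. The inductive hypothesis then forces each rational tail coefficient to be larger than the corresponding coefficient of $\Theta_a$. For $n\geq3$ there is a moving curve of degree zero against $\Theta_a$ that meets the boundary only in rational tails, and it has negative degree against the divisor. For $n=2$ this curve is not available for dimension reasons. We use one whose degree against $\Theta_a$ is positive, and show by an exact evaluation that this degree is small enough.

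In \S\ref{limit} we fix $n$ and also treat classes with negative $\psi$ coefficients. Use as coordinates $y=(y_0,\dots,y_n)$ for the class $4g^2\sum_{i\geq1}y_i\psi_i-12y_0\lambda$, and define the convex cone
\begin{equation*}
K_n:=\left\{y\in\RR^{n+1}\;\big|\; y_1,\dots,y_n\geq0 \text{ and } y_0\leq\left(\sqrt{y_1}+\dots+\sqrt{y_n}\right)^2\right\}.
\end{equation*}

\begin{restatable}{thm}{Limit}\label{thm:limit}
Fix $n\geq1$. As $g\to\infty$, both $\Effb(\Mgn)$ and the intersection of $\Effb(\Mgnb)$ with the span of $\lambda,\psi_1,\dots,\psi_n$ converge to $K_n$.
\end{restatable}

Convergence here is in the Hausdorff distance after intersecting with the unit ball. Although the Picard rank of $\Mgn$ does not depend on $g$, we obtain the following.

\begin{restatable}{cor}{Rays}\label{cor:rays}
Fix $n\geq2$ and $N\geq 1$. For all large $g$ the cone $\Effb(\Mgn)$ cannot be generated by $N$ rays.
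\end{restatable}

These results are asymptotic. We do not determine $t(a)$ for a fixed genus, and we do not describe $\Effb(\Mgnb)$ in the directions of the boundary classes.

\section{Preliminaries}

\subsection{Divisor classes and effective cones}\label{classes}
We work over $\mathbb C$ with $g\geq3$ and $n\geq1$. Divisors, Picard groups and Chow groups have real coefficients. Let $\delta_0$ be the class of the divisor of irreducible nodal curves in $\Mgnb$. Let $\delta_{h:S}$ be the class of the divisor $\Delta_{h:S}$ of curves with a separating node, one side of which has genus $h$ and carries the markings $S$. Sums over $\delta_{h:S}$ count each divisor once. We write $\delta$ for the total boundary and $\kappa=12\lambda+\sum\psi_i-\delta$, which is ample. The classes $\psi_i$ are nef.

Let $\varphi:\Mgnb\longrightarrow\Mb_g$ forget the marked points. The space of curves with rational tails is $\Mrt_{g,n}=\varphi^{-1}(\MM_g)$. Its boundary divisors are the $\Delta_{0:S}$ with $|S|\geq2$, and $\Mrt_{g,1}=\MM_{g,1}$.

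The classes $\lambda,\psi_1,\dots,\psi_n$ form a basis of $\Pic(\Mgn)$, by~\cite{ArbarelloCornalba}. Let $\Eff(\Mgn)$ be the cone of classes of effective divisors in this space. The classes in its closure $\Effb(\Mgn)$ are called \emph{pseudo-effective}. Restriction maps $\Effb(\Mgnb)$ into $\Effb(\Mgn)$.

The class $\lambda$ is ample on $\MM_g$, being the pullback of an ample class under the quasi-finite Torelli map. The Weierstrass divisor has class $\binom{g+1}2\psi-\lambda$ on $\MM_{g,1}$. Hence $\lambda$ and all the $\psi_i$ are effective on $\Mgn$, and a combination of them with all coefficients positive lies in the interior of $\Eff(\Mgn)$. Adding such a combination to a pseudo-effective class gives an effective class.

For the statements about $\Mgnb$ in large genus we need the following theorem.

\begin{thm}[{\cite[Theorem 1.1]{BG}}]\label{thm:BG}
There is a constant $C$ such that $s_g\leq C/(\log g)^2$ for all $g\geq 2$.
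\end{thm}

\subsection{Height classes}\label{heights}
For a weight vector $a$ put $a_S=\sum_{i\in S}a_i$ and $w_{h:S}=2h-1-a_S$. Exchanging the two sides of the node changes only the sign of $w_{h:S}$. Define on $\Mgnb$
\begin{equation}\label{theta}
\Theta_a:=\sum_{i=1}^n(a_i+1)^2\psi_i-\kappa-\sum w_{h:S}^2\,\delta_{h:S}
=\Psi_a-12\lambda+\delta-\sum w_{h:S}^2\,\delta_{h:S}.
\end{equation}
On $\Mrt_{g,n}$ this becomes
\begin{equation}\label{thetart}
\Theta_a=\Psi_a-12\lambda-\sum_{|S|\geq2}a_S(a_S+2)\,\delta_{0:S}.
\end{equation}

Let $\mathcal J\longrightarrow\MM_g$ be the universal Jacobian and let $\theta$ be the class of the principal polarisation, normalised to be symmetric and trivial along the zero section. It is relatively ample and $[N]^*\theta=N^2\theta$. Further, $\theta^{g+1}=0$ by the decomposition of Deninger and Murre~\cite{DeningerMurre}. Suppose $a$ is rational and $m>0$ is a common denominator of the $a_i$. Contracting the rational tails and taking
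\begin{equation*}
\OO_C\left(\textstyle\sum ma_ip_i\right)\otimes K_C^{-m}
\end{equation*}
defines a morphism $u:\Mrt_{g,n}\longrightarrow\mathcal J$. Hain's formula~\cite{Hain} states that
\begin{equation}\label{hain}
u^*\theta=\frac{m^2}{2}\,\Theta_a .
\end{equation}
Two consequences will be used, which extend to real weights by continuity. First,
\begin{equation}\label{nilpotent}
\Theta_a^{g+1}=0\qquad\text{on }\Mrt_{g,n}.
\end{equation}
Second, let $a/S$ be the weight vector obtained by replacing the entries indexed by $S$ with the single entry $a_S$. On
\begin{equation*}
\Delta_{0:S}\cap\Mrt_{g,n}\cong\Mb_{0,|S|+1}\times\Mrt_{g,n-|S|+1}
\end{equation*}
the morphism $u$ factors through the second projection, so $\Theta_a$ restricts to the pullback of $\Theta_{a/S}$.

The next proposition is the classical Hodge index argument for heights, as in~\cite{Szpiro}.

\begin{prop}\label{inner}
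For every weight vector $a$, the classes $\Theta_a$ and $\Psi_a-(12-s_g)\lambda$ are pseudo-effective on $\Mgnb$, and $\Psi_a-12\lambda$ is pseudo-effective on $\Mgn$.
\end{prop}

\begin{proof}
Let $\pi$ be the universal curve over $\Mgnb$, with sections $\sigma_i$ and relative dualising class $\omega$. The class $A_0=\sum a_i\sigma_i-\omega$ has degree zero on the fibres, and Mumford's formula $\pi_*\omega^2=12\lambda-\delta$ gives
\begin{equation*}
-\pi_*A_0^2=\Psi_a-12\lambda+\delta .
\end{equation*}
Over each $\Delta_{h:S}$ let $E_{h:S}$ be the divisor swept out by the side of genus $h$ with markings $S$. On this side $A_0$ has degree $-w_{h:S}$ and $E_{h:S}$ has degree $-1$. Twisting at any other node does not change the total degree on this side. Hence
\begin{equation*}
A=A_0-\sum w_{h:S}E_{h:S}
\end{equation*}
has degree zero on both sides of every separating node, and
\begin{equation*}
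-\pi_*A^2=-\pi_*(A\cdot A_0)=-\pi_*A_0^2-\sum w_{h:S}^2\,\delta_{h:S}=\Theta_a .
\end{equation*}
On the total space of a generically smooth family over a complete curve, $A$ has degree zero on the fibre, so $A^2\leq0$ by the Hodge index theorem. Thus $\Theta_a$ is non-negative on every complete irreducible curve meeting $\Mgn$. A class that is non-negative on all movable curves is pseudo-effective~\cite{BDPP}, so $\Theta_a$ is pseudo-effective. It restricts to $\Psi_a-12\lambda$ on $\Mgn$.

Finally, by~\eqref{theta},
\begin{equation*}
\Psi_a-(12-s_g)\lambda=\Theta_a+\varphi^*(s_g\lambda-\delta)+\sum_{0<h<g}w_{h:S}^2\,\delta_{h:S}+\sum_{|S|\geq 2}a_S(a_S+2)\,\delta_{0:S},
\end{equation*}
and each term on the right is pseudo-effective.
\end{proof}

\subsection{Hodge integrals}
For a class $\xi$ on $\Mgnb$ write
\begin{equation*}
\langle\xi\rangle:=\int_{\Mgnb}\lambda_g\lambda_{g-1}\,\xi .
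\end{equation*}
Only the part of $\xi$ of codimension $g-2+n$ contributes. As $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\Mb_g$, see~\cite{Faber}, the number $\langle\xi\rangle$ depends only on the restriction of $\xi$ to $\Mrt_{g,n}$.

Faber's intersection number formula, for which see~\cite{GetzlerPandharipande}\cite{BuryakShadrin}, states that for positive $k_i$ with sum $g-2+n$,
\begin{equation}\label{faber}
\langle\psi_1^{k_1}\cdots\psi_n^{k_n}\rangle=\frac{(2g-3+n)!}{\prod_i(2k_i-1)!!}\,C_g,\qquad C_g:=\frac{|B_{2g}|}{2^{2g-1}(2g)!}>0 .
\end{equation}
Here $B_{2g}$ is the Bernoulli number. With $(-1)!!=1$, the formula remains true when exactly one $k_i$ is zero, by the string equation and induction on $n$.

We will need the polynomials
\begin{equation*}
F_n(x_1,\dots,x_n):=\left\langle\exp\tfrac12\left(x_1^2\psi_1+\dots+x_n^2\psi_n-\kappa\right)\right\rangle
\end{equation*}
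for $n=1,2$. Integrals of this form arise from double ramification cycles, and related evaluations appear in~\cite[\S3.2]{JPPZ} and in the work of Blot, Rossi and Sauvaget~\cite{BRS}.

\begin{prop}\label{residue}
There is a constant $e_g$, depending only on $g$, such that
\begin{align*}
F_1(x)&=C_g\,(2g-2)!\,\Res_{z=0}\frac{\cosh xz}{\sinh^{2g-1}z}\,dz,\\
F_2(x_1,x_2)&=C_g\,(2g-1)!\,\Res_{z=0}\frac{\cosh x_1z\,\cosh x_2z}{z\,\sinh^{2g}z}\,dz+e_g .
\end{align*}
\end{prop}

\begin{proof}
Put $T(\psi)=\psi(1-e^{\psi/2})$. The standard conversion of powers of $\kappa$ into additional marked points~\cite{KMZ} gives
\begin{equation*}
F_n=\sum_{m\geq0}\frac1{m!}\Bigl\langle\prod_{i=1}^n e^{x_i^2\psi_i/2}\prod_{j=1}^mT(\psi_{n+j})\Bigr\rangle ,
\end{equation*}
where the $m$th term is an integral over $\Mb_{g,n+m}$. Every additional point has exponent at least two. Hence~\eqref{faber} applies to all monomials for $n=1$. For $n=2$ it applies to all monomials except those with $k_1=k_2=0$, and these contribute only to the constant term.

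Give $\psi_i^k$ the weight $z^{2k}/(2k-1)!!$ for $i\leq n$ and the weight $z^{2k-2}/(2k-1)!!$ for $i>n$. Then $e^{x_i^2\psi_i/2}$ becomes $\cosh x_iz$ and $T$ becomes $1-\sinh z/z$. The dimension condition selects the coefficient of $z^{2(g-2+n)}$. With $\chi=2g-2+n$ we have
\begin{equation*}
\sum_{m\geq0}\frac{(\chi-1+m)!}{m!}\left(1-\frac{\sinh z}z\right)^m=(\chi-1)!\left(\frac z{\sinh z}\right)^{\chi}.
\end{equation*}
Multiplying by $C_g\prod\cosh x_iz$ and taking the coefficient of $z^{2(g-2+n)}$ gives
\begin{equation*}
C_g\,(\chi-1)!\,\Res_{z=0}\frac{z^{1-n}\prod_i\cosh x_iz}{\sinh^\chi z}\,dz,
\end{equation*}
as required.
\end{proof}

To evaluate these residues, substitute $e^{2z}=1+v$. For every $N\geq1$ this gives
\begin{equation}\label{basicresidue}
(N-1)!\,\Res_{z=0}\frac{e^{xz}}{\sinh^Nz}\,dz=(N-1)!\,2^{N-1}\binom{(x+N)/2-1}{N-1}=\prod_{j=1}^{N-1}(x+N-2j).
\end{equation}
The right side is an even function of $x$ for $N$ odd and an odd function for $N$ even. So $e^{xz}$ may be replaced by $\cosh xz$ in the first case and by $\sinh xz$ in the second.

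\subsection{Moving curves}
We call a curve class on $\Mgnb$ \emph{moving} if it has non-negative degree against every effective divisor.

\begin{defn}
For a weight vector $a$ of length $n$, set $j=\min(g,\,g-3+n)$ and
\begin{equation*}
B_a:=\lambda_g\lambda_{g-1}\,\Theta_a^{\,j}\,\psi_1^{\,g-3+n-j}.
\end{equation*}
\end{defn}

Thus the degree of $B_a$ against a divisor $D$ is $\langle D\,\Theta_a^{g-2}\rangle$ for $n=1$, is $\langle D\,\Theta_a^{g-1}\rangle$ for $n=2$, and is $\langle D\,\Theta_a^g\psi_1^{n-3}\rangle$ for $n\geq3$. It depends only on the restriction of $D$ to $\Mrt_{g,n}$.

\begin{prop}\label{moving}
The class $B_a$ is moving.
\end{prop}

\begin{proof}
By continuity we may assume that $a$ is rational. Since $\theta$ is relatively ample and $\lambda$ is ample on $\MM_g$, there is an integer $r>0$ such that $\theta+r\lambda$ is ample on $\mathcal J$. In particular it is semiample, that is, a multiple is generated by global sections. Its pullback $N^2\theta+r\lambda$ under $[N]$ is semiample for every $N\geq 1$. By~\eqref{hain}, the class $\Theta_a+\varepsilon\lambda$ is therefore semiample on $\Mrt_{g,n}$ for a sequence of positive rational numbers $\varepsilon\to0$. The class $\psi_1+\varepsilon\kappa$ is ample.

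Let $D$ be a prime divisor on $\Mgnb$. If it is disjoint from $\Mrt_{g,n}$ then $B_a\cdot D=0$. Otherwise, cutting $D$ by general members of these base point free systems represents
\begin{equation*}
D\,(\Theta_a+\varepsilon\lambda)^j(\psi_1+\varepsilon\kappa)^{g-3+n-j}
\end{equation*}
on $\Mrt_{g,n}$ by an effective cycle $Z$ of dimension $2g-1$, possibly zero. The bracket of this class equals the degree of $\lambda_g\lambda_{g-1}$ on the closure of $Z$ in $\Mgnb$.

The Hodge bundle is nef~\cite{Fujita}. By Fulton and Lazarsfeld~\cite{FultonLazarsfeld}, Schur polynomials in the Chern classes of a nef bundle have non-negative degree on effective cycles, and by Pieri's rule so do products of Chern classes. Hence the bracket is non-negative. Letting $\varepsilon\to0$ gives $B_a\cdot D\geq0$.
\end{proof}

\section{The universal curve}\label{universal}

For $n=1$ the only weight vector is $(2g-2)$. In this section we write $\Theta$ and $B$ for the corresponding classes, so that $\Theta=4g(g-1)\psi-12\lambda$ on $\MM_{g,1}$.

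\begin{prop}\label{product}
For every real number $c$,
\begin{equation*}
\left\langle(c\psi-12\lambda)^{g-1}\right\rangle=2^{g-1}(g-1)!\,C_g\prod_{j=1}^{g-1}\bigl(c-4j(j-1)\bigr).
\end{equation*}
In particular $\langle\Theta^{g-1}\rangle=2^{g-1}(g-1)!\,R$, where $R:=4^{g-1}(2g-2)!\,C_g>0$.
\end{prop}

\begin{proof}
Proposition~\ref{residue} and~\eqref{basicresidue} with $N=2g-1$ give
\begin{equation*}
F_1(x)=C_g\prod_{j=1}^{g-1}\left(x^2-(2j-1)^2\right).
\end{equation*}
On $\MM_{g,1}$ we have $x^2\psi-\kappa=(x^2-1)\psi-12\lambda$. Setting $c=x^2-1$ gives the first formula. At $c=4g(g-1)$ the $j$th factor is $4(g-j)(g+j-1)$, and the numbers $g-j$ and $g+j-1$ together run once through $1,\dots,2g-2$.
\end{proof}

\begin{prop}\label{onepoint}
If $c\psi-12t\lambda$ is pseudo-effective on $\MM_{g,1}$, then
\begin{equation*}
c\geq 4t(g-1)\left(g-\frac{2g-1}H\right).
\end{equation*}
\end{prop}

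\begin{proof}
Take the logarithmic derivative of the formula of Proposition~\ref{product} at $c=4g(g-1)$. This gives
\begin{equation*}
(g-1)\frac{B\cdot\psi}{B\cdot\Theta}=\sum_{j=1}^{g-1}\frac1{4(g-j)(g+j-1)}=\frac1{4(2g-1)}\sum_{j=1}^{g-1}\left(\frac1{g-j}+\frac1{g+j-1}\right)=\frac H{4(2g-1)} .
\end{equation*}
As $B\cdot\Theta>0$ we have $B\cdot\psi>0$, and
\begin{equation*}
B\cdot12\lambda=4g(g-1)\,B\cdot\psi-B\cdot\Theta=4(g-1)\left(g-\frac{2g-1}H\right)B\cdot\psi .
\end{equation*}
By Proposition~\ref{moving}, the functional $B$ is non-negative on $\Eff(\MM_{g,1})$ and hence on its closure.
\end{proof}

\Universal*

\begin{proof}
If $s\psi-\lambda$ is pseudo-effective on $\Mb_{g,1}$, then Proposition~\ref{onepoint} with $t=1/12$ gives the lower bound for $s$. By Proposition~\ref{inner} the class $4g(g-1)\psi-(12-s_g)\lambda$ is pseudo-effective on $\Mb_{g,1}$. We have $s_g<12$ since $12\lambda-\delta$ is ample on $\Mb_g$, and the upper bound follows. The limit follows from $H\to\infty$ and Theorem~\ref{thm:BG}.
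\end{proof}

\section{Several marked points}\label{several}

We give the induction as a series of propositions. The first lowers the number of marked points.

\begin{prop}\label{restrict}
Let $D$ be an effective divisor on $\Mgn$ whose closure in $\Mrt_{g,n}$ has class
\begin{equation*}
\sum_{i=1}^nc_i\psi_i-\ell\lambda-\sum_{|S|\geq2}b_S\,\delta_{0:S}.
\end{equation*}
Then for each $S$ the class
\begin{equation*}
b_S\psi_\star+\sum_{i\notin S}c_i\psi_i-\ell\lambda
\end{equation*}
is effective on $\MM_{g,n-|S|+1}$, where the points are labelled by $\star$ and the complement of $S$.
\end{prop}

\begin{proof}
Fix a general smooth rational curve marked by $S$ and one further point. Attaching this point to $p_\star$ defines a morphism $\MM_{g,n-|S|+1}\longrightarrow\Delta_{0:S}$. The closure of $D$ does not contain $\Delta_{0:S}$ and the rational curve is general, so the image is not contained in its support. Hence the pullback of the closure is effective. Under this pullback $\delta_{0:S}$ becomes $-\psi_\star$, the other boundary classes and the $\psi_i$ with $i\in S$ vanish, and $\lambda$ and the remaining $\psi_i$ are preserved.
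\end{proof}

The second proposition evaluates the top power of the height class for two points. For $0\leq x\leq2g-2$ set
\begin{equation*}
P(x):=\frac1{2^gg!}\left\langle\Theta_{(x,\,2g-2-x)}^{\,g}\right\rangle .
\end{equation*}

\begin{prop}\label{twopoint}
With $R$ as in Proposition~\ref{product},
\begin{equation*}
P(x)=2R\int_0^x v\prod_{j=1}^{2g-2}\left(1-\frac vj\right)dv .
\end{equation*}
Further, $0<P(x)<2R/H^2$ for $0<x<2g-2$.
\end{prop}

\begin{proof}
On $\Mrt_{g,2}$ we have
\begin{equation*}
\Theta_{(x,\,2g-2-x)}=(x+1)^2\psi_1+(2g-1-x)^2\psi_2-\kappa-(2g-1)^2\delta_{0:\{1,2\}} .
\end{equation*}
Since $\psi_i\,\delta_{0:\{1,2\}}=0$, the terms of the $g$th power that involve $\delta_{0:\{1,2\}}$ do not depend on $x$. Hence $P(x)-F_2(x+1,2g-1-x)$ is constant. Put $y=2x-2g+2$. Then
\begin{equation*}
\cosh\bigl((x+1)z\bigr)\cosh\bigl((2g-1-x)z\bigr)=\tfrac12\left(\cosh2gz+\cosh yz\right).
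\end{equation*}
Differentiating in $x$, Proposition~\ref{residue} and~\eqref{basicresidue} with $N=2g$ give
\begin{equation*}
P'(x)=C_g\,(2g-1)!\,\Res_{z=0}\frac{\sinh yz}{\sinh^{2g}z}\,dz=2^{2g-1}C_g\;x(x-1)\cdots(x-2g+2)=2R\,x\prod_{j=1}^{2g-2}\left(1-\frac xj\right).
\end{equation*}
For $x=0$ the height class on $\Mrt_{g,2}$ is $4g(g-1)(\psi_2-\delta_{0:\{1,2\}})-12\lambda$, which is pulled back under the map forgetting $p_1$. So $P(0)=0$ by the projection formula, and the integral formula follows.

Exchanging the two points shows that $P(x)=P(2g-2-x)$, so for the inequalities we may assume $0<x\leq g-1$. Let $f(v)$ be the integrand. It has sign $(-1)^k$ on the interval $(k,k+1)$, and
\begin{equation*}
|f(v+1)|=\frac{v+1}{2g-2-v}\,|f(v)|,\qquad\text{where}\quad \frac{v+1}{2g-2-v}<1\quad\text{for }0\leq v\leq g-2 .
\end{equation*}
Hence the integrals of $f$ over $[0,1],[1,2],\dots,[g-2,g-1]$ alternate in sign and strictly decrease in absolute value. It follows that
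\begin{equation*}
0<\int_0^xf(v)\,dv\leq\int_0^1f(v)\,dv\leq\int_0^1ve^{-Hv}\,dv<\frac1{H^2}.\qedhere
\end{equation*}
\end{proof}

\begin{prop}\label{induction}
Let $\tau=H/(H-2)$. If $a$ is a weight vector with all entries positive, then $\Psi_a-12\tau\lambda$ is not effective on $\Mgn$.
\end{prop}

\begin{proof}
We use induction on $n$. If $c\psi-12\tau\lambda$ is effective on $\MM_{g,1}$, then Proposition~\ref{onepoint} gives
\begin{equation}\label{margin}
c\geq 4g(g-1)+\frac{4(g-1)}{H-2}.
\end{equation}
As $\Psi_{(2g-2)}=4g(g-1)\psi$, this settles the case $n=1$.

Now let $n\geq2$ and suppose that $\Psi_a-12\tau\lambda$ is the class of an effective divisor on $\Mgn$. Let $D$ be its closure. By~\eqref{thetart}, on $\Mrt_{g,n}$ we can write
\begin{equation}\label{compare}
D=\Theta_a-12(\tau-1)\lambda-\sum_{|S|\geq2}\beta_S\,\delta_{0:S},
\end{equation}
where $\beta_S=b_S-a_S(a_S+2)$ in the notation of Proposition~\ref{restrict}. That proposition shows that
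\begin{equation}\label{merged}
\Psi_{a/S}+\beta_S\psi_\star-12\tau\lambda
\end{equation}
is effective on $\MM_{g,n-|S|+1}$. If $\beta_S\leq0$, then adding the effective class $-\beta_S\psi_\star$ contradicts the inductive hypothesis. Hence $\beta_S>0$ for every $S$.

By Proposition~\ref{moving} the numbers $B_a\cdot D$, $B_a\cdot\lambda$ and $B_a\cdot\delta_{0:S}$ are non-negative. Since $\tau>1$, equation~\eqref{compare} gives
\begin{equation}\label{key}
B_a\cdot\Theta_a\geq\beta_S\;B_a\cdot\delta_{0:S}\qquad\text{for every }S .
\end{equation}

Suppose $n=2$ and take $S=\{1,2\}$. Applying~\eqref{margin} to the class~\eqref{merged} gives $\beta_S\geq4(g-1)/(H-2)$. The restriction of $\Theta_a$ to $\Delta_{0:S}\cap\Mrt_{g,2}\cong\MM_{g,1}$ is $\Theta_{(2g-2)}$, so
\begin{equation*}
B_a\cdot\delta_{0:S}=2^{g-1}(g-1)!\,R\qquad\text{and}\qquad B_a\cdot\Theta_a=2^gg!\,P(a_1).
\end{equation*}
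Then~\eqref{key} and Proposition~\ref{twopoint} give
\begin{equation*}
\frac{4(g-1)}{H-2}\leq\beta_S\leq\frac{2g\,P(a_1)}R<\frac{4g}{H^2}.
\end{equation*}
This is impossible, as $H^2/(H-2)\geq8>g/(g-1)$.

Suppose $n\geq3$ and take $S=\{1,\dots,n-1\}$. By~\eqref{nilpotent} we have $B_a\cdot\Theta_a=0$. On $\Delta_{0:S}\cap\Mrt_{g,n}\cong\Mb_{0,n}\times\Mrt_{g,2}$ the class $\psi_1$ is pulled back from the first factor, and $\Theta_a$ is the pullback of $\Theta_{(a_S,a_n)}$ from the second. Hence
\begin{equation*}
B_a\cdot\delta_{0:S}=\left\langle\Theta_{(a_S,a_n)}^{\,g}\right\rangle\int_{\Mb_{0,n}}\psi_1^{n-3}=2^gg!\,P(a_S).
\end{equation*}
This is positive by Proposition~\ref{twopoint}, since $0<a_S<2g-2$. As $\beta_S>0$, we again contradict~\eqref{key}.
\end{proof}

\Main*

\begin{proof}
The lower bounds are Proposition~\ref{inner}, and $\overline t(a)\leq t(a)$ by restriction. Let $\tau=H/(H-2)$ and suppose that $\Psi_a-12t\lambda$ is pseudo-effective on $\Mgn$ for some $t>\tau$. Choose $t'$ with $\tau<t'<t$. Any weight vector $a'$ with positive entries that is close enough to $a$ satisfies
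\begin{equation*}
a_i'(a_i'+2)>\frac{t'}t\,a_i(a_i+2)\qquad\text{for all }i .
\end{equation*}
Then
\begin{equation*}
\Psi_{a'}-12\tau\lambda=\frac{t'}t\left(\Psi_a-12t\lambda\right)+\left(\Psi_{a'}-\frac{t'}t\Psi_a\right)+12(t'-\tau)\lambda
\end{equation*}
is the sum of a pseudo-effective class and a combination of $\lambda,\psi_1,\dots,\psi_n$ with all coefficients positive. By \S\ref{classes} it is effective, contrary to Proposition~\ref{induction}. Hence $t(a)\leq\tau$.

The bounds depend only on $g$, and the last statement follows from $H\sim\log g$ and Theorem~\ref{thm:BG}.
\end{proof}

\Slope*

\begin{proof}
Take $a_i=(2g-2)/n$ for all $i$. Then $a_i(a_i+2)=4(g-1)(g-1+n)/n^2$, so
\begin{equation*}
s_{g,n}=\frac{(g-1)(g-1+n)}{3n^2\,\overline t(a)},
\end{equation*}
and Theorem~\ref{thm:main} applies.
\end{proof}

\section{The limit cone}\label{limit}

Theorem~\ref{thm:main} concerns classes whose $\psi$ coefficients are non-negative. To describe the whole cone we first show that a negative coefficient must be small compared with the others.

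\begin{prop}\label{negative}
If $\sum c_i\psi_i-\ell\lambda$ is pseudo-effective on $\Mgn$, then
\begin{equation*}
(2g-1)c_i+\sum_{j\neq i}c_j\geq0\qquad\text{for every }i .
\end{equation*}
\end{prop}

\begin{proof}
It suffices to treat an effective divisor $D$ and $i=1$. We use induction on $n$ and the notation of Proposition~\ref{restrict}. Put $c=\sum_{j\geq2}c_j$.

Fix a general curve with general points $p_2,\dots,p_n$ and let $p_1$ move along it. The resulting family lies in $\Mrt_{g,n}$ and is not contained in the closure of $D$. It has degree $2g-3+n$ against $\psi_1$, degree one against $\psi_j$ and $\delta_{0:\{1,j\}}$ for $j\geq2$, and degree zero against $\lambda$ and the other boundary classes. Hence
\begin{equation*}
(2g-3+n)c_1+c\geq\sum_{j\geq2}b_{\{1,j\}} .
\end{equation*}
For $n=1$ this gives $c_1\geq0$, as required. For $n\geq2$, Proposition~\ref{restrict} and the inductive hypothesis give $(2g-1)b_{\{1,j\}}\geq c_j-c$. Summing over $j\geq 2$ we obtain
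\begin{equation*}
(2g-1)(2g-3+n)c_1+(2g-1)c\geq-(n-2)c ,
\end{equation*}
that is, $(2g-3+n)\bigl((2g-1)c_1+c\bigr)\geq0$.
\end{proof}

\Limit*

\begin{proof}
In the coordinates $y$, let $E_g$ be $\Effb(\Mgn)$ and let $E_g'\subseteq E_g$ be the intersection of $\Effb(\Mgnb)$ with the span of $\lambda$ and the $\psi_i$. By compactness of the unit ball, it is enough to show that every point of $K_n$ is a limit of points of $E_g'$, and that every subsequential limit of points of $E_g$ lies in $K_n$.

The cone $K_n$ is generated by $(-1,0,\dots,0)$ and the points $(1,u_1^2,\dots,u_n^2)$ with $u_i\geq0$ and $\sum u_i=1$. The first is the class $12\lambda$, which lies in every $E_g'$. For the others take $a=(2g-2)u$. By Proposition~\ref{inner} the class $\Psi_a-(12-s_g)\lambda$ lies in $E'_g$. Its coordinates are
\begin{equation*}
y_0=1-\frac{s_g}{12},\qquad y_i=\frac{a_i(a_i+2)}{4g^2},
\end{equation*}
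and they tend to $(1,u_1^2,\dots,u_n^2)$ by Theorem~\ref{thm:BG}.

Conversely, suppose $y^{(g)}\in E_g$ tends to $y$ along a sequence of genera. Dividing the inequality of Proposition~\ref{negative} by $2g-1$ and passing to the limit gives $y_i\geq0$ for $i\geq1$. If $y\notin K_n$, then after rescaling we may assume
\begin{equation*}
y_0>1>\sqrt{y_1}+\dots+\sqrt{y_n} .
\end{equation*}
Choose $u_i>\sqrt{y_i}$ with $\sum u_i=1$ and set $a=(2g-2)u$. For large $g$ we have $a_i(a_i+2)>4g^2y_i^{(g)}$ for all $i$. Adding positive multiples of the $\psi_i$ to $y^{(g)}$ then shows that $t(a)\geq y_0^{(g)}$. The right side tends to $y_0>1$, while $t(a)\to1$ by Theorem~\ref{thm:main}. This is a contradiction.
\end{proof}

\Rays*

\begin{proof}
Suppose that for infinitely many $g$ the cone $E_g$ is generated by unit vectors $v_1^{(g)},\dots,v_N^{(g)}$. Passing to a subsequence, these converge to unit vectors $v_1,\dots,v_N\in K_n$. As $K_n$ is closed and contains no line, there is a linear form that is positive on $K_n\setminus\{0\}$. It is bounded below by a positive constant on the $v_k^{(g)}$ for large $g$. Hence, when the terms of a bounded sequence $y^{(g)}\in E_g$ are written as non-negative combinations of the $v_k^{(g)}$, the coefficients are bounded. By Theorem~\ref{thm:limit} it follows that $v_1,\dots,v_N$ generate $K_n$.

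But the section of $K_n$ given by $y_1+y_2=1$ and $y_3=\dots=y_n=0$ is
\begin{equation*}
\left\{(y_0,y_1)\;\big|\;0\leq y_1\leq1,\quad y_0\leq1+2\sqrt{y_1(1-y_1)}\right\},
\end{equation*}
which is bounded above by an arc of an ellipse. So $K_n$ is not polyhedral, a contradiction.
\end{proof}

\end{document}
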